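\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\bm}{\mathbf m}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sign}
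\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{On denoising the Sherrington--Kirkpatrick model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a sample from the zero-field Sherrington--Kirkpatrick Gibbs measure can be denoised optimally in quadratic time. This holds at every inverse temperature $\beta>1$ and for every informative memoryless observation, however weak. As an application, the posterior can be sampled in quadratic time in normalized Wasserstein distance.
\end{abstract}
\maketitle

\section{Introduction}

Let $J$ be an $N\times N$ GOE matrix, with density proportional to $\exp(-N|J|_F^2/4)$. The Sherrington--Kirkpatrick (SK) Hamiltonian and Gibbs measure on $\{\pm1\}^N$ are
\[
H_N(\bs)=\tfrac12\,\bs\cdot J\bs,\qquad G_N(\bs)=Z_N(J)^{-1}e^{\beta H_N(\bs)}.
\]
Draw $\bs$ from $G_N$, pass each spin through a noisy channel, and call the result $\by$. This paper asks whether the posterior mean $\bm=\E[\bs\mid J,\by]$ can be computed efficiently. For Gaussian noise, $\bm$ is the drift of stochastic localization \cite{Eld} and, up to an affine map, the score of the associated diffusion model. For erasures, it is the vector of conditional marginals used by sequential samplers.

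At high temperature the question is well understood. El Alaoui, Montanari and Sellke \cite{EMS} computed $\bm$ by approximate message passing and used it to sample from $G_N$. With the work of Celentano \cite{Cel}, their sampler covers all $\beta<1$. For sampling in total variation, see \cite{LSS,DHMR}, and for the replica symmetric regime with a field, see \cite{Li}. Score approximation at high temperature is studied in \cite{MW}, and the hardness of denoising in other glassy models in \cite{GDKZ}.

The analysis in \cite{EMS} replaces $(J,\bs)$ by a rank-one planted model. This replacement fails for $\beta>1$, where the prior has full replica symmetry breaking \cite{Lop}. In that regime, disorder chaos rules out every stable sampler for $G_N$ \cite{EMS}. Sufficiently strong fields restore tractability \cite{BER}, but to our knowledge no efficient way to compute $\bm$ from a weak observation was known for any $\beta>1$. We show that any positive amount of information per spin is enough, both to compute $\bm$ and to sample from the posterior.

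\subsection{Main results}
Fix $\beta>1$. A \emph{channel} is a probability measure $\pi$ on $[-1,1]$ with mean zero. Given $\bs$, the observations $y_i$ are independent with laws $(1+\sigma_iy)\pi(dy)$. The posterior is then
\[
G_N^{\by}(\bs)\propto G_N(\bs)\prod_i(1+y_i\sigma_i).
\]
Every memoryless channel with binary input takes this form once its output is replaced by the posterior mean of a uniform bit. Gaussian noise corresponds to $y_i=\tanh(t\sigma_i+\sqrt t\,Z_i)$. Revealing a fraction $p$ of the spins corresponds to $\pi=(1-p)\delta_0+\frac p2(\delta_1+\delta_{-1})$. Only $\pi=\delta_0$ carries no information.

A \emph{program} is a finite list of instructions, independent of $N$, acting on finitely many input vectors in $\R^N$. Each instruction either multiplies an available vector by $J$ or applies a Lipschitz function coordinatewise to several available vectors. A program therefore costs $O(N^2)$ operations.

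Let $\zeta$ be the Parisi measure, write $\zeta(s)=\zeta([0,s])$, and let $u$ solve
\[
u_s+\tfrac{\beta^2}2\big(u_{xx}+\zeta(s)u_x^2\big)=0,\qquad u(1,x)=\log\cosh x .
\]
Lopatto \cite[Theorem 1.1]{Lop} proved that the support of $\zeta$ is an interval $[0,q_*]$ with $0<q_*<1$. For a Brownian motion $B$, let
\begin{equation}\label{eq:X}
dX_s=\beta^2\zeta(s)u_x(s,X_s)\,ds+\beta\,dB_s,\qquad X_0=0,\qquad 0\le s\le q_* .
\end{equation}
Given $X$, let $\sigma$ be a sign with mean $\tanh X_{q_*}$. Let $y$ be the output of the channel on $\sigma$, and let $Z$ be an independent standard Gaussian. With $a\oplus y=(a+y)/(1+ay)$, put
\begin{equation}\label{eq:psi}
x_\gamma=X_{q_*}+\gamma\sigma+\sqrt\gamma\,Z,\qquad \psi_\pi(\gamma)=\E(\tanh x_\gamma\oplus y)^2 .
\end{equation}
We will see that $q=\psi_\pi(\beta^2(q-q_*))$ has a unique solution $q_\pi\in[q_*,1]$. Our main result is the following.

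\begin{thm}\label{thm:main}
Let $\beta>1$ and $\pi\ne\delta_0$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is a program with input $\by$ whose output $\hat\bm$ satisfies
\[
\limsup_{N\to\infty}\frac1N\E|\hat\bm-\bm|^2\le\varepsilon .
\]
\item The optimal error satisfies $N^{-1}\E|\bs-\bm|^2\to1-q_\pi$.
\end{enumerate}
\end{thm}

\begin{rem}
Without an observation the optimal error is $1$. With any observation it is at most $1-q_*$, and $1-q_*\le1/\beta$ by \eqref{eq:marg} below. So the optimal error jumps at zero information, and yet there is no computationally hard phase. For instance, suppose that an arbitrarily small fraction of the spins is revealed. Then $\sgn\hat\bm$ asymptotically misses at most a fraction $1/(2\beta)+\sqrt\varepsilon$ of all the spins, on average.
\end{rem}

Our application is to sampling. Let $\mathsf W_2$ be the Wasserstein distance for the Euclidean norm.

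\begin{thm}\label{thm:sample}
Let $\beta>1$, $\pi\neq\delta_0$ and $\varepsilon>0$. There is a program whose inputs are $\by$ and finitely many independent standard Gaussian vectors, with the following property. If $\hat G_N^{\by}$ is the conditional law, given $(J,\by)$, of the sign of its output, then
\[
\limsup_{N\to\infty}\frac1N\,\E\,\mathsf W_2\big(\hat G_N^{\by},G_N^{\by}\big)^2\le\varepsilon .
\]
\end{thm}

The programs depend on $\beta$, $\pi$ and $\varepsilon$. We obtain no bound on their length, and we do not treat $\beta=\infty$.

The proof replaces $J$ by an explicit operator on an $L^2$ space. There the ancestors of the sampled state become the martingale $u_x(s,X_s)$. The main step, in Section \ref{sec:core}, shows that a program which knows these ancestors up to some level can use the observation to learn them up to a higher level.

Several other ingredients come from earlier work. The change of measure in Lemma \ref{lem:tilt} extends the one used by Auffinger and Jagannath \cite[Lemma 3.2]{AJ}, following \cite{JT}, to pass from cavity fields to local fields. The planted model of Section \ref{sec:planted} is built on Montanari's incremental message passing \cite{Mon}. The log-concavity of the disorder given the sample is used by Aronow and Lopatto \cite{AL}. Optimality is proved by an area argument, as in \cite{MMU,DAM}.

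\section{A limiting operator}

\subsection{Preliminaries}
We use the following facts from \cite{AC1,AC2,JT}, which are collected in \cite[Section 2]{Lop}. The function $u$ is even in $x$, and its $x$-derivatives of positive order are bounded and continuous. Moreover, $|u_x|\le1$ and $0<u_{xx}\le1$. The processes $M_s=u_x(s,X_s)$ and $D_s=u_{xx}(s,X_s)$ satisfy
\begin{equation}\label{eq:ito}
dM_s=\beta D_s\,dB_s,\qquad dD_s=-\beta^2\zeta(s)D_s^2\,ds+\beta u_{xxx}(s,X_s)\,dB_s,
\end{equation}
and $\E M_s^2=s$ on the support of $\zeta$. Also $u(q_*,x)=\log\cosh x+\beta^2(1-q_*)/2$, so that $D_{q_*}=1-M_{q_*}^2$. Since the support is $[0,q_*]$, it follows that
\begin{equation}\label{eq:marg}
\E M_s^2=s,\qquad\beta^2\E D_s^2=1,\qquad \E D_s=\int_s^1\zeta(t)\,dt\qquad(0\le s\le q_*).
\end{equation}
With $A=\int_0^1s\zeta(s)\,ds$, the Parisi formula \cite{Tal} reads
\begin{equation}\label{eq:parisi}
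N^{-1}\E\log Z_N\to\mathcal P=\log2+u(0,0)-\beta^2A/2 .
\end{equation}
All $\sigma$-fields below are completed.

\subsection{Definition of the operator}
Let $(\Omega,\Pp)$ be generated by the following independent objects: the Brownian motion $B$, uniform variables $\theta\in[-1,1]$ and $z\in[0,1]$, uniform signs $(\epsilon_n)$, and standard Gaussians $(Z_j)$. Let $\cH=L^2(\Omega,\Pp)$, with inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. Set
\[
\sigma=\sgn(M_{q_*}-\theta),\qquad\tau=\sigma-M_{q_*}.
\]
By \eqref{eq:marg}, the maps $Ia=\int a\,dM$ and $I_0a=\int a\,dB$ are isometries from $L^2[0,q_*]$ into $\cH$. Note that $I^*\tau=0$. Fix an isometry $\Xi$ from $\cH$ into the closed span of the $Z_j$, and define
\begin{equation}\label{eq:T}
\Gamma=I_0I^*+\Xi(1-II^*),\qquad Tf=\Gamma f+\Gamma^*f+\beta\ip f\tau\tau .
\end{equation}
Thus $\Gamma$ is an isometry into a Gaussian space, and $T$ is bounded and self-adjoint.

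Any program can be run on $\cH$, with $T$ in place of $J$. As inputs we allow square-integrable functions of $(\sigma,z)$. In $\R^N$ these are evaluated at $(\sigma_i,z_i)$, where the $z_i$ are i.i.d.\ uniform and independent of $(J,\bs)$. The variable $z$ encodes all the noise in the observations.

We say that a random pair $(J,\bs)$ \emph{converges to} $(T,\sigma)$ if, for any two programs, the outputs in $\R^N$ and in $\cH$ satisfy $N^{-1}\mathbf f\cdot\mathbf g\to\ip fg$ in probability. If the pair depends on a second parameter $n$, we let $N\to\infty$ and then $n\to\infty$. The following is proved in Section \ref{sec:proof}.

\begin{prop}\label{prop:limit}
If $\bs$ is drawn from $G_N$, then $(J,\bs)$ converges to $(T,\sigma)$.
\end{prop}

We will often use that programs are stable. If $\|J\|_{op}$ and $\|J'\|_{op}$ are bounded by a constant, then the outputs on $(J,\mathbf w)$ and $(J',\mathbf w')$ differ in norm by at most
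\begin{equation}\label{eq:stable}
C\big(|\mathbf w-\mathbf w'|+\|J-J'\|_{op}(\sqrt N+|\mathbf w|)\big).
\end{equation}
Likewise, outputs in $\cH$ are continuous under convergence of the inputs and strong convergence of the operator. Both statements follow by induction on the instructions.

\subsection{The fields that a program can compute}
For $f\in\cH$, define
\begin{equation}\label{eq:W}
W(f)=\beta\Gamma f+\beta^2Kf,\qquad Kf=\int_0^{q_*}(I^*f)(s)\,\zeta(s)M_s\,ds+\ip f\tau\sigma .
\end{equation}
Then $W$ is a bounded linear map, $W(M_s)=X_s$, and $|Kf|\le2\|f\|$ pointwise. Put
\[
V=\sigma W(\sigma)-\int u(s,X_s)\,d\zeta(s).
\]

\begin{lem}\label{lem:tilt}
The measure $\Pp_0=e^{-V}\Pp$ is a probability measure. Under it, $\sigma$, $z$ and $W$ are independent, $\sigma$ is uniform, $z$ keeps its law, and $W$ is a centered Gaussian process with covariance $\beta^2\ip fg$.
\end{lem}

\begin{proof}
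We have $W(Ia)=\int a\,dX$. By Girsanov's theorem and It\^o's formula, the law of $X$ has density
\[
\exp\Big(\int_0^{q_*}\zeta(s)\,du(s,X_s)\Big)=\exp\Big(u(q_*,X_{q_*})-\int u(s,X_s)\,d\zeta(s)\Big)
\]
with respect to the law of $\beta B$. Given $X$, the law of $\sigma$ has density $e^{\sigma X_{q_*}}/\cosh X_{q_*}$ with respect to the uniform law. Given $(X,\sigma,z)$, the restriction of $W$ to $\ker I^*$ is Gaussian with covariance $\beta^2\ip fg$ and mean $\beta^2\ip f\tau\sigma$. Its density with respect to the centered law is $\exp(\sigma W(\tau)-\beta^2(1-q_*)/2)$. The product of the three densities is $e^V$.
\end{proof}

Let $F=\phi(\sigma,z,W(f_1),\dots,W(f_k))$, where $\phi$ is bounded and is $C^1$ with bounded derivatives in its last $k$ arguments. We call such an $F$ a cylinder function. Gaussian integration by parts under $\Pp_0$ gives, for $v\in\cH$,
\begin{equation}\label{eq:ibp}
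\E[W(v)F]=\beta^2\sum_j\ip v{f_j}\E\,\partial_j\phi+\beta^2\E[FU_v],\qquad U_v=\ip v\sigma\sigma-\int\ip v{M_s}M_s\,d\zeta(s).
\end{equation}

\begin{lem}\label{lem:onsager}
For every cylinder function, $\beta TF=W(F)+\beta^2\sum_j(\E\,\partial_j\phi)f_j$.
\end{lem}

\begin{proof}
Let $c(s)=\ip v{M_s}$ and $c_1=\ip v\sigma$. Then $c'=I^*v$, and
\[
2\ip{Kv}v=2\int_0^{q_*}\zeta cc'\,ds+2c_1\big(c_1-c(q_*)\big)=c_1^2-\int c^2d\zeta+\ip v\tau^2 .
\]
By polarization, $U_v=(K+K^*)v-\ip v\tau\tau$. Inserting this and \eqref{eq:W} in \eqref{eq:ibp} yields
\[
\beta\Gamma^*F=\beta^2\Big(\sum_j(\E\,\partial_j\phi)f_j+KF-\ip F\tau\tau\Big).
\]
Now add $\beta\Gamma F+\beta^2\ip F\tau\tau$ to both sides.
\end{proof}

Let $\cY$ be a $\sigma$-field generated by functions of $(\sigma,z)$; it represents the observation. Let $y=\E[\sigma\mid\cY]$, and let $\pi$ be the law of $y$. Then $y$ is an output of the channel $\pi$. Set $\cG_0=\cY$, let $\cG_{k+1}$ be generated by $\cY$ and $W(L^2(\cG_k))$, and put $\cG=\bigvee_k\cG_k$. As $W$ is continuous, $\cG$ is generated by $\cY$ and $W(L^2(\cG))$.

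\begin{lem}\label{lem:closure}
The closure in $\cH$ of the outputs of programs with $\cY$-measurable inputs is $L^2(\cG)$.
\end{lem}

\begin{proof}
Call this closure $\cA$. It is a subspace containing $L^2(\cG_0)$, and it is preserved by $T$ and by Lipschitz functions. Suppose that $L^2(\cG_k)\subset\cA$. Cylinder functions built from $\cY$ and $W(L^2(\cG_{k-1}))$ are dense in $L^2(\cG_k)$; for $k=0$ we use $\cY$ alone. By Lemma \ref{lem:onsager}, $W$ maps them into $\cA$. Hence $W(L^2(\cG_k))\subset\cA$, and so $L^2(\cG_{k+1})\subset\cA$. Conversely, the same lemma shows that $T$ preserves $L^2(\cG)$.
\end{proof}

\section{Recovery of the ancestors}\label{sec:core}

The goal of this section is the following.

\begin{prop}\label{prop:core}
If $\pi\ne\delta_0$, then $X_s$ is $\cG$-measurable for every $s\le q_*$.
\end{prop}

\subsection{Preliminaries}
Let $\cF_s$ be the filtration of $X$, and let $r$ be the largest $s\le q_*$ with $\cF_s\subset\cG$. It exists because $X$ is continuous. We assume that $r<q_*$ and derive a contradiction.

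Write $P=\E[\,\cdot\mid\cG]$. Since $X_s=W(M_s)$, there is a sequence of points $q\downarrow r$ in $(r,q_*)$ with $\delta=\|M_q-PM_q\|>0$. In this section, $o(1)$ refers to this sequence, and integrals against $d\zeta$ run over $(r,q_*]$. Note that $\delta\le\sqrt{q-r}$. Define
\[
v=\frac{M_q-PM_q}\delta,\qquad g=W(v),\qquad c(s)=\ip v{M_s},\qquad c_1=\ip v\sigma,
\]
\[
U=U_v=c_1\sigma-\int c(s)M_s\,d\zeta,\qquad S=\sigma-\int M_s\,d\zeta .
\]
Then $|c|,|c_1|\le1$, $c(q)=\delta$, and $c=0$ on $[0,r]$. By \eqref{eq:W}, each moment of $g$ is bounded uniformly in $q$. We also have $X_q=\hat X+\delta g$, where $\hat X=W(PM_q)$ is $\cG$-measurable.

Under $\Pp_0$, the variable $g$ has law $N(0,\beta^2)$ and is independent of $\sigma$, $z$ and $(W(f))_{f\perp v}$. Let $\partial$ be the derivative in $g$ with these other variables fixed. Since $v\perp L^2(\cG)$, every $\cG$-measurable variable is independent of the coordinate $g$. Moreover,
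\begin{equation}\label{eq:partial}
\partial\sigma=0,\qquad\partial M_s=c(s)D_s,\qquad\partial V=U,\qquad\partial U=-\int c(s)^2D_s\,d\zeta\le0 .
\end{equation}

We will apply the next lemma twice.

\begin{lem}\label{lem:algebra}
Let $\Delta\ge0$ be a bounded random variable and let $\cG''$ be a $\sigma$-field. Put
\[
[F,F']=\beta^2\E[\Delta\Cov(F,F'\mid\cG'')],\qquad\omega(s)=1-\beta^2\E[\Delta D_s],\qquad\kappa=1-[S,S]-\int\omega\,d\zeta .
\]
Suppose that, up to errors of size at most $\epsilon$,
\begin{equation}\label{eq:linear}
c_1=[\sigma,U],\qquad\omega(s)c(s)=[M_s,U]\quad(r<s\le q_*).
\end{equation}
Then, up to errors of size at most $6\epsilon$,
\begin{equation}\label{eq:quad}
[U,U]=c_1^2-\int\omega c^2d\zeta,\qquad[U-c_1S,U-c_1S]+\int\omega\,(c-c_1)^2d\zeta+\kappa c_1^2=0 .
\end{equation}
\end{lem}

\begin{proof}
Linear combinations of \eqref{eq:linear} give the first identity and $[S,U]=c_1-\int\omega c\,d\zeta$. The second identity follows by expanding $[U-c_1S,U-c_1S]$.
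\end{proof}

Let $[\cdot,\cdot]_0$, $\omega_0$ and $\kappa_0$ correspond to $\Delta=D_r$ and $\cG''=\cG$. They do not depend on $q$. The observation enters the proof only through the following lemma.

\begin{lem}\label{lem:kappa}
We have $\omega_0(s)>0$ for $r<s\le q_*$, and $\kappa_0>0$.
\end{lem}

\begin{proof}
By \eqref{eq:marg}, $\omega_0(s)=\frac{\beta^2}2\|D_s-D_r\|^2$. This is positive since $\E D_s<\E D_r$.

Integration by parts in $s$ gives $S-\E[S\mid\cF_r]=\tau+\int_r^{q_*}\zeta(s)\,dM_s$. Using \eqref{eq:ito}, we get
\[
\Var(S\mid\cF_r)=\E\Big[D_{q_*}-\int_r^{q_*}\zeta(s)\,dD_s\Bigm|\cF_r\Big]=\zeta(r)D_r+\int\E[D_s\mid\cF_r]\,d\zeta .
\]
Therefore $\beta^2\E[D_r\Var(S\mid\cF_r)]=1-\int\omega_0\,d\zeta$. Since $\cF_r\subset\cG$, it follows that
\[
\kappa_0=\beta^2\,\E\big[D_r\big(\E[S\mid\cG]-\E[S\mid\cF_r]\big)^2\big].
\]
Now $D_r>0$, the variable $y$ is $\cG$-measurable, and $\E[y\mid X,\sigma]=\sigma\,\E y^2$. Hence
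\[
\E\big[(S-\E[S\mid\cF_r])\,y\big]=\E y^2\,\Big(1-q_*+\int_r^{q_*}\zeta(s)\,ds\Big)>0,
\]
and the two conditional expectations above cannot coincide.
\end{proof}

\subsection{Proof of Proposition \ref{prop:core}}
We first show that the direction $v$ asymptotically does not feel the tilt $e^V$.

\begin{lem}\label{lem:small}
We have $\epsilon_q:=|c_1|+\int|c|\,d\zeta\to0$.
\end{lem}

\begin{proof}
Taylor's formula gives $(M_q-u_x(q,\hat X))/\delta=D_qg+O(\delta g^2)$. Applying $1-P$, we see that $v-(1-P)(D_rg)\to0$ in $\cH$. Let $F$ be $\sigma$ or one of the $M_s$. Integrating by parts in $g$, we obtain, uniformly in $F$,
\[
\ip vF=\E[D_r\,g\,(F-PF)]+o(1)=\beta^2\E[D_r\,\partial F]+[F,U]_0+o(1).
\]
By \eqref{eq:partial}, this is \eqref{eq:linear} with errors $o(1)$. Lemma \ref{lem:algebra} now gives
\[
\int\omega_0(c-c_1)^2d\zeta+\kappa_0c_1^2=o(1).
\]
The claim follows from Lemma \ref{lem:kappa} and the boundedness of $c$.
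\end{proof}

To finish we need a version of \eqref{eq:linear} with no error. Let $\cG'$ be generated by $\cG$ and $g$. We view $\cG'$-measurable variables as functions of $g$ with $\cG$-measurable coefficients, and we denote their derivatives by a prime. For example, $v$ is $\cG'$-measurable and $v'=D_q$.

Given $\cG$, the variable $g$ has density
\[
\rho(t)\propto\exp\big(\Lambda(t)-t^2/(2\beta^2)\big),\qquad e^{\Lambda(g)}=\E_0[e^V\mid\cG'].
\]
We differentiate under $\E_0$ and use \eqref{eq:partial}. For $F$ equal to $\sigma$ or $M_s$, this gives
\begin{equation}\label{eq:Lambda}
\Lambda'=\E[U\mid\cG'],\qquad\Lambda''\le\Var(U\mid\cG'),\qquad\E[F\mid\cG']'=\E[\partial F\mid\cG']+\Cov(F,U\mid\cG').
\end{equation}
Note that $\Lambda''$ is bounded and $|\Lambda'|\le\epsilon_q\le2$. Define the Stein weight
\begin{equation}\label{eq:stein}
\bar D(t)=\frac1{\beta^2\rho(t)}\int_t^\infty v(x)\rho(x)\,dx,
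\end{equation}
and write $\bar D=\bar D(g)$.

\begin{lem}\label{lem:stein}
We have $0\le\bar D\le C$, where $C$ depends only on $\beta$. Furthermore, $\bar D\to D_r$ in $\cH$.
\end{lem}

\begin{proof}
The function $v$ is increasing, $1$-Lipschitz, and centered under $\rho$. Hence $\bar D\ge0$. Since $|\Lambda'|\le2$, the first two moments of $\rho$ are bounded, so that $|v(t)|\le|t|+C$. For $t\ge0$,
\[
\bar D(t)=\beta^{-2}\int_0^\infty v(t+x)\exp\Big(\Lambda(t+x)-\Lambda(t)-\frac{2tx+x^2}{2\beta^2}\Big)dx .
\]
This is bounded uniformly in $t\ge0$, because $\int_0^\infty te^{-tx/\beta^2}dx\le\beta^2$. For $t<0$ we argue in the same way, replacing $\int_t^\infty$ by $-\int_{-\infty}^t$ in \eqref{eq:stein}.

Next, the mean of $\rho$ is $\beta^2\E[\Lambda'\mid\cG]=O(\epsilon_q)$. Taylor's formula thus gives
\[
v(t)=u_{xx}(q,\hat X)\,t+O\big((\epsilon_q+\delta)(1+t^2)\big).
\]
Since $\beta^{-2}\int_0^\infty(t+x)e^{-(2tx+x^2)/(2\beta^2)}dx=1$, it follows that $\bar D(t)-u_{xx}(q,\hat X)\to0$ uniformly for bounded $t$. Finally, $g$ is tight and $u_{xx}(q,\hat X)\to D_r$ in probability.
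\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Let $[\cdot,\cdot]$, $\omega$ and $\kappa$ correspond to $\Delta=\bar D$ and $\cG''=\cG'$. By \eqref{eq:stein}, we have $\E[v\,\chi(g)]=\beta^2\E[\bar D\,\chi'(g)]$ whenever $\chi$ and $\chi'$ are bounded. Take $\chi=\E[F\mid\cG']$ and use \eqref{eq:Lambda}. This shows that \eqref{eq:linear} holds exactly, and hence so does \eqref{eq:quad}. By Lemma \ref{lem:stein} and the inclusion $\cG\subset\cG'$,
\[
[S,S]\le[S,S]_0+o(1),\qquad\sup|\omega-\omega_0|=o(1).
\]
Thus $\kappa\ge\kappa_0/2$ once $q$ is close to $r$.

Since $M_q$ is $\cG'$-measurable, $[M_q,U]=0$. As $c(q)>0$, equation \eqref{eq:linear} forces $\omega(q)=0$. That is, $\E[\bar DD_q]=\beta^{-2}=\E D_q^2$. Put $\eta=\|\bar D-D_q\|$. Then
\begin{equation}\label{eq:eta}
\eta^2=\E\bar D^2-\E[\bar DD_q],\qquad\omega(s)=\frac{\beta^2}2\big(\|\bar D-D_s\|^2-\eta^2\big)\ge-\frac{\beta^2}2\eta^2,
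\end{equation}
where we used \eqref{eq:marg} again. The second identity in \eqref{eq:quad} and Lemma \ref{lem:small} give
\[
\kappa c_1^2\le\frac{\beta^2}2\eta^2\int(c-c_1)^2d\zeta\le o(1)\,\eta^2 .
\]
The first identity in \eqref{eq:quad} then gives
\begin{equation}\label{eq:UU}
[U,U]\le c_1^2+\frac{\beta^2}2\eta^2\int c^2d\zeta\le o(1)\,\eta^2 .
\end{equation}

On the other hand, \eqref{eq:stein} says that $\beta^2\bar D'+(\beta^2\Lambda'-t)\bar D=-v$. Differentiating this, we find
\[
\beta^2\rho^{-1}(\rho\bar D')'+(\beta^2\Lambda''-1)\bar D=-D_q .
\]
Multiply by $\bar D\rho$ and integrate. There are no boundary terms, since $\bar D'$ grows at most linearly and $\rho$ has Gaussian tails. Taking expectations and using \eqref{eq:eta}, \eqref{eq:Lambda} and \eqref{eq:UU}, we obtain
\[
\eta^2+\beta^2\E(\bar D')^2=\beta^2\E[\Lambda''\bar D^2]\le C\,[U,U]\le o(1)\,\eta^2 .
\]
For $q$ close to $r$ we conclude that $\eta=0$ and $\bar D'=0$. Since $\rho>0$ everywhere, the function $t\mapsto u_{xx}(q,\hat X+\delta t)$ is then constant. This is impossible, because $\delta>0$, $u_{xx}>0$ and $u_x$ is bounded.
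\end{proof}

\section{The entropy of the posterior}

\subsection{The fixed point}
We next identify the best estimator that a program can reach.

\begin{lem}\label{lem:contract}
For every channel $\pi$ and every $\gamma\ge0$,
\[
\beta^2\psi_\pi'(\gamma)=\beta^2\E\big(1-(\tanh x_\gamma\oplus y)^2\big)^2\le e^{-\gamma/2}\int\sqrt{1-y^2}\,d\pi .
\]
Consequently $q_\pi$ is well defined, it depends continuously on $\pi$, and $q_{\delta_0}=q_*$.
\end{lem}

\begin{proof}
Let $\varphi_\gamma$ be the density of $N(0,\gamma)$. By Lemma \ref{lem:tilt}, the pair $(\sigma,X_{q_*})$ has density $\frac12e^{\sigma x}f_0(x)$, where
\[
f_0(x)\propto\varphi_{\beta^2q_*}(x)\,\E_0\big[e^{-\int u(s,X_s)d\zeta}\bigm|X_{q_*}=x\big].
\]
The function $f_0$ is even. Under $\Pp_0$, the path $X$ is a linear function of its endpoint and an independent Brownian bridge. Since $u$ is convex in $x$, Pr\'ekopa's theorem shows that $f_0$ is log-concave (compare \cite{Lop}).

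The pair $(\sigma,x_\gamma)$ has density $\frac12e^{\sigma x}f_\gamma(x)$, with $f_\gamma=e^{-\gamma/2}f_0*\varphi_\gamma$. In particular $\tanh x_\gamma\oplus y=\E[\sigma\mid x_\gamma,y]$. The equality in the lemma is then the usual formula for the derivative of the mean square error in a Gaussian channel.

Write $y=\tanh\lambda$. Then $\cosh x+y\sinh x=\sqrt{1-y^2}\cosh(x+\lambda)$, and so
\[
\psi_\pi'(\gamma)=\int_{|y|<1}\sqrt{1-y^2}\int f_\gamma(x)\sech^3(x+\lambda)\,dx\,d\pi(y).
\]
The function $f_0*\sech^3$ is even and log-concave. Its maximum is therefore $\int f_0\sech^3=\E D_{q_*}^2=\beta^{-2}$. This proves the inequality.

It follows that $\psi_\pi(\beta^2(q-q_*))-q$ is strictly decreasing on $[q_*,1]$. It is nonnegative at $q_*$, nonpositive at $1$, and jointly continuous in $(\pi,q)$. For $\pi=\delta_0$ it vanishes at $q_*$. The remaining claims follow.
\end{proof}

\begin{lem}\label{lem:m}
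Let $\pi\neq\delta_0$ and $m=\E[\sigma\mid\cG]$. Then $\|m\|^2=q_\pi$ and $m=\tanh W(m)\oplus y$. Moreover,
\begin{equation}\label{eq:Wm}
W(m)=X_{q_*}+\beta^2(q_\pi-q_*)\sigma+\beta\,\Xi(m-M_{q_*}).
\end{equation}
Thus $W(m)$ has the form of $x_\gamma$ in \eqref{eq:psi}, with $\gamma=\beta^2(q_\pi-q_*)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:core}, $e^V$ is the product of $e^{\sigma W(m)}e^{\sigma W(\sigma-m)}$ and a $\cG$-measurable factor. Under $\Pp_0$, the variable $W(\sigma-m)$ is symmetric and independent of $(\sigma,\cG)$, and $\E_0[\sigma\mid\cG]=y$. Bayes' rule gives $m=\tanh W(m)\oplus y$.

Let $q=\|m\|^2$. All the $M_s$ lie in $L^2(\cG)$, so $I^*(m-M_{q_*})=0$. For the same reason,
\[
\ip{m-M_{q_*}}\tau=\|m-M_{q_*}\|^2=q-q_* .
\]
Hence \eqref{eq:W} gives \eqref{eq:Wm} with $q$ in place of $q_\pi$. The last term in \eqref{eq:Wm} is Gaussian and independent of $(X,\sigma,z)$. So $q=\psi_\pi(\beta^2(q-q_*))$, and $q=q_\pi$.
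\end{proof}

\subsection{An area bound}\label{sec:area}
Let $h(a)$ be the entropy of a sign with mean $a$. Let $h_\pi(a)$ be the conditional entropy of that sign given the output of the channel $\pi$. Both $h$ and $h-h_\pi$ are continuous and concave on $[-1,1]$, the latter because mutual information is concave in the input law.

Fix $\pi\ne\delta_0$, and give each site an independent label $l$, uniform on $[0,1]$. The labels are always observed. For $p\in[0,1]$, we observe $y^p=y\mathbf 1\{l\le p\}$. For $p\in(1,2]$, we observe $y^p=\sigma$ if $l\le p-1$, and $y^p=y$ otherwise. Call a site \emph{hidden} if $l>p$ in the first case, and if $l>p-1$ in the second. The law $\pi_p$ of $y^p$ is a channel. It is affine in $p$ on $[0,1]$ and on $[1,2]$. Define
\[
\Phi(p,q)=\E h_{\pi_p}\big(\tanh x_{\beta^2(q-q_*)}\big)-\frac{\beta^2}4(1-q)^2,\qquad\fs(p)=\max_{q\in[q_*,1]}\Phi(p,q).
\]
By the I-MMSE formula \cite{GSV}, $\partial_q\Phi=\frac{\beta^2}2\big(\psi_{\pi_p}(\beta^2(q-q_*))-q\big)$. So the unique maximizer is $q_{\pi_p}$. In particular,
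\begin{equation}\label{eq:s0}
\fs(0)=\E h(M_{q_*})-\frac{\beta^2}4(1-q_*)^2,\qquad\fs(2)=0 .
\end{equation}
By the envelope theorem, $\fs$ is $C^1$ on $[0,1]$ and on $[1,2]$, with $\fs'(p)=\partial_p\Phi(p,q_{\pi_p})$. Let $k=h-h_\pi$ if $p<1$, and let $k=h$ if $p>1$. Let $m^p$ be the estimator of Lemma \ref{lem:m} for the observation $(l,y^p)$. That lemma gives
\begin{equation}\label{eq:rate}
-\fs'(p)=\E[k(m^p)\mid\text{hidden}],\qquad p\in(0,1)\cup(1,2).
\end{equation}

For a random pair $(J,\bs)$, let $\fs_N(p)=N^{-1}\Ent(\bs\mid J,\mathbf l,\by^p)$, where $\Ent$ is the Shannon entropy. Let $\bm^p$ be the corresponding posterior mean. The function $\fs_N$ is a polynomial on each of the two intervals. Differentiating one site at a time and using the chain rule for entropy, we get
\begin{equation}\label{eq:rateN}
-\fs_N'(p)=\frac1N\sum_i\E[k(m_i^p)\mid i\text{ hidden}]\in[0,\log2].
\end{equation}

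\begin{lem}\label{lem:area}
Suppose that $(J,\bs)$ converges to $(T,\sigma)$, possibly with a second parameter. Then
\[
\limsup\,(-\fs_N'(p))\le-\fs'(p)\quad\text{for }p\in(0,1)\cup(1,2),\qquad\text{and}\qquad\limsup\fs_N(0)\le\fs(0).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a concave polynomial on $[-1,1]$ with $\sup|\chi-k|\le\epsilon$; a Bernstein polynomial will do. Let $\hat\bm\in[-1,1]^N$ be the output of a program whose inputs are functions of $(l,y^p)$. Concavity gives
\[
k(m_i^p)\le\epsilon+\chi(\hat m_i)+\chi'(\hat m_i)(m_i^p-\hat m_i).
\]
Both $\hat m_i$ and the event that $i$ is hidden are functions of $(J,\mathbf l,\by^p)$. We may therefore replace $m_i^p$ by $\sigma_i$ on the right when we take expectations. Hence
\[
\limsup\,(-\fs_N'(p))\le\epsilon+\E\big[\chi(\hat m)+\chi'(\hat m)(\sigma-\hat m)\bigm|\text{hidden}\big].
\]
By Lemma \ref{lem:closure}, we may let $\hat m\to m^p$. The term containing $\chi'$ then vanishes, since $m^p=\E[\sigma\mid\cG]$. Sending $\epsilon\to0$ and using \eqref{eq:rate} proves the first claim. The second follows by integrating over $p$, using Fatou's lemma and $\fs_N(2)=\fs(2)=0$.
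\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first construct a pair that converges to $(T,\sigma)$. We then show that it is close to the true pair.

\subsection{A planted model}\label{sec:planted}
Fix $n\ge2$. Let $b=q_*/n$, $t_j=jb$, and $\xi_j=(B_{t_j}-B_{t_{j-1}})/\sqrt b$. Consider the Euler scheme
\[
X_0^n=0,\qquad X_j^n=X_{j-1}^n+\beta\sqrt b\,\xi_j+\beta^2b\,\zeta(t_{j-1})u_x(t_{j-1},X_{j-1}^n).
\]
By Gronwall's inequality, $\max_j\|X_j^n-X_{t_j}\|\to0$. Set $e_0=\epsilon_n$. For $1\le j<n$, let $e_j$ be the unit vector in $\cH$ that is a positive multiple of
\[
u_{xx}(t_{j-1},X_{j-1}^n)\,\max(-n,\min(\xi_j,n)).
\]
The $e_j$ are orthonormal. For $j\geq1$, $e_j$ is an odd Lipschitz function of $\xi_1,\dots,\xi_j$. Let $\iota_j=b^{-1/2}\mathbf 1_{(t_{j-1},t_j]}$, and define
\[
I_nf=\sum_{j=0}^{n-1}\ip f{\iota_{j+1}}e_j,\qquad\Gamma_n=I_0I_n^*+\Xi(1-I_nI_n^*).
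\]
Then $\Gamma_n$ is an isometry into a Gaussian space independent of $(\epsilon_n,\theta,z)$. Since $\Gamma_ne_j=\xi_{j+1}$, we have
\begin{equation}\label{eq:iamp}
\xi_{j+1}=(\Gamma_n+\Gamma_n^*)e_j-\sum_{i<j}\ip{e_j}{\xi_{i+1}}e_i .
\end{equation}

Let $J^0$ be a GOE matrix. Let $\be_0$ and $\boldsymbol\theta$ be independent vectors whose entries are i.i.d.\ copies of $\epsilon_n$ and $\theta$. Run \eqref{eq:iamp} with $J^0$ in place of $\Gamma_n+\Gamma_n^*$, keeping the same deterministic coefficients. This produces vectors $\be_j$ and $\mathbf a=\tanh\mathbf X_n^n$. Let $\Pi$ be the orthogonal projection onto the span of $\be_0,\dots,\be_{n-1}$. The \emph{planted pair} is
\[
\bs=\sgn(\mathbf a-\boldsymbol\theta),\qquad J=J^0+\frac\beta N\bt\bt^{\mathsf T},\qquad\text{where }\bt=(1-\Pi)(\bs-\mathbf a).
\]
Conjugate $J^0$ by a diagonal sign matrix, and apply the same matrix to $\be_0$ and $\boldsymbol\theta$. This preserves their joint law. All the functions used are odd, so it also applies that matrix to $\bs$. Hence $\bs$ is uniform on $\{\pm1\}^N$.

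\begin{lem}\label{lem:planted}
The planted pair converges to $(T,\sigma)$.
\end{lem}

\begin{proof}
Let $a_n=\tanh X_n^n$, $\sigma_n=\sgn(a_n-\theta)$ and $\tau_n=\sigma_n-a_n$. Fix $n$, and apply Lemma \ref{lem:SE} to $J^0$ and $\Gamma_n$. The sign function and the square-integrable inputs can be approximated by Lipschitz functions, using \eqref{eq:stable} and the fact that $a_n-\theta$ has no atoms.

Given $(J^0,\be_0)$, the entries of $\bs-\mathbf a$ are independent and centered. So $\E|\Pi(\bs-\mathbf a)|^2\le n$. Multiplication by $J$ thus amounts, up to $o(\sqrt N)$, to multiplication by $J^0$ plus a convergent scalar times $\bs-\mathbf a$. By induction on the instructions, as $N\to\infty$ the planted pair converges to
\[
\big(\Gamma_n+\Gamma_n^*+\beta\ip\cdot{\tau_n}\tau_n,\ \sigma_n\big).
\]

Now let $n\to\infty$. Then $\sigma_n\to\sigma$ and $\tau_n\to\tau$ in $\cH$. The variables $e_j-I\iota_j$, $1\le j<n$, are martingale differences, and hence orthogonal. By \eqref{eq:ito} and \eqref{eq:marg}, their norms tend to zero uniformly in $j$. Therefore
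\[
\big\|I_n-IR_n-\ip\cdot{\iota_1}e_0\big\|_{op}\to0,\qquad\text{where }R_nf=\sum_{j=1}^{n-1}\ip f{\iota_{j+1}}\iota_j .
\]
Both $R_n$ and $R_n^*$ converge strongly to the identity, and both $\iota_1$ and $e_0=\epsilon_n$ converge weakly to zero. So $I_n\to I$ and $I_n^*\to I^*$ strongly. The same then holds for $\Gamma_n$ and $\Gamma_n^*$, which proves the lemma.
\end{proof}

\subsection{Comparison with the Gibbs measure}
We use Talagrand's transport inequality in the form of \cite{OV}. If $\nu$ has density proportional to $\exp(-N|J|_F^2/4-\phi(J))$ with $\phi$ convex, then every law $\nu'$ satisfies
\begin{equation}\label{eq:T2}
\mathsf W_2(\nu',\nu)^2\le\frac4N\KL(\nu'\,\|\,\nu),
\end{equation}
where $\mathsf W_2$ refers to the Frobenius norm. We also use two identities that are checked in Appendix \ref{app:id}:
\begin{equation}\label{eq:ids}
\ip\sigma{T\sigma}=2\beta A,\qquad\fs(0)=\mathcal P-\beta^2A .
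\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Let $\mu$ and $\mu'$ be the laws of the true pair and the planted pair. Let $\mu_0$ be the product of the GOE law and the uniform law on spins. Below, $o(1)$ refers to $N\to\infty$ followed by $n\to\infty$.

Since $J\be_j=J^0\be_j$, the data $\mathcal D=(\be_0,J\be_0,\dots,J\be_{n-1})$ can be recovered from $(\be_0,J)$ by the recursion \eqref{eq:iamp}. These data have the same law as they would for a GOE matrix. Given $\mathcal D$, the spins are independent with means $a_i$. Given also $\bs$, the block $(1-\Pi)J(1-\Pi)$ is a GOE block shifted by $\beta\bt\bt^{\mathsf T}/N$. By the chain rule for relative entropy and \eqref{eq:s0},
\begin{equation}\label{eq:KL0}
\frac1N\KL(\mu'\|\mu_0)\le\log2-\frac1N\sum_i\E h(a_i)+\frac{\beta^2}{4N^2}\E|\bt|^4=\log2-\fs(0)+o(1).
\end{equation}

The spins are uniform under $\mu'$. So the relative entropy of the $J$-marginal of $\mu'$ with respect to the GOE law equals
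\[
\KL(\mu'\|\mu_0)-N\log2+\Ent_{\mu'}(\bs\mid J).
\]
This is $o(N)$ by \eqref{eq:KL0} and Lemmas \ref{lem:area} and \ref{lem:planted}. The function $N^{-1}\log Z_N$ is $(\beta/2)$-Lipschitz in the Frobenius norm. Hence \eqref{eq:T2} and \eqref{eq:parisi} give $N^{-1}\E_{\mu'}\log Z_N=\mathcal P+o(1)$. By Lemma \ref{lem:planted} and \eqref{eq:ids}, we also have $N^{-1}\E_{\mu'}H_N(\bs)=\beta A+o(1)$. Here uniform integrability follows from the moment bounds on $\|J^0\|_{op}$.

Since $d\mu/d\mu_0=2^Ne^{\beta H_N(\bs)}/Z_N$, these estimates and \eqref{eq:ids} yield
\[
\frac1N\KL(\mu'\|\mu)\le-\fs(0)-\beta^2A+\mathcal P+o(1)=o(1).
\]
By gauge symmetry, $\bs$ is uniform under $\mu$ as well. Under $\mu$, the conditional law of $J$ given $\bs$ has the form required in \eqref{eq:T2}, with the convex function $\phi=\log Z_N-\beta H_N(\bs)$. We can therefore couple the two pairs so that their spins agree and their matrices satisfy $\E|J-J'|_F^2=o(1)$. The proposition now follows from \eqref{eq:stable} and Lemma \ref{lem:planted}.
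\end{proof}

\subsection{Optimality}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the notation of Section \ref{sec:area} for the true pair. By \eqref{eq:parisi}, Proposition \ref{prop:limit} and \eqref{eq:ids},
\[
\fs_N(0)=N^{-1}\E\big[\log Z_N-\beta H_N(\bs)\big]\to\mathcal P-\beta^2A=\fs(0).
\]
Thus $\int_0^2(\fs_N'-\fs')\,dp\to0$. With the pointwise bound of Lemma \ref{lem:area}, this implies that $\fs_N'\to\fs'$ in $L^1[0,2]$.

Conditioning reduces entropy, so \eqref{eq:rateN} gives $-\fs_N'(p)\le N^{-1}\sum_i\E h(m_i)$ for $p>1$. Average this over $p\in(1,1+\epsilon)$, let $N\to\infty$, and then let $\epsilon\to0$. We obtain
\begin{equation}\label{eq:lower}
\liminf_N\frac1N\sum_i\E h(m_i)\ge-\fs'(1+)=\E h(m),
\end{equation}
where $m$ is the estimator of Lemma \ref{lem:m} for the observation $y$.

The function $h(a)+a^2/2$ is concave. Hence there is a polynomial $\chi$ with $\chi''\le-1$ and $\sup|\chi-h|\le\epsilon$ on $[-1,1]$. For a program with input $\by$ and output $\hat\bm\in[-1,1]^N$,
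\[
\tfrac12(m_i-\hat m_i)^2\le\chi(\hat m_i)+\chi'(\hat m_i)(m_i-\hat m_i)-h(m_i)+\epsilon .
\]
Take expectations, and replace $m_i$ by $\sigma_i$ in the term containing $\chi'$. Proposition \ref{prop:limit} and \eqref{eq:lower} give
\[
\limsup_N\frac1{2N}\E|\bm-\hat\bm|^2\le\E\big[\chi(\hat m)+\chi'(\hat m)(\sigma-\hat m)\big]-\E h(m)+\epsilon .
\]
Lipschitz functions of $y$ are dense among the square-integrable ones. So Lemma \ref{lem:closure} allows us to let $\hat m\to m$, and the right side then has a limit of at most $2\epsilon$. This proves (1). Part (2) follows, because $N^{-1}\E|\bs-\hat\bm|^2\to\|\sigma-\hat m\|^2$ and $\|\sigma-m\|^2=1-q_\pi$.
\end{proof}

We record a consequence. Let $\cY$ be any observation with $\pi\neq\delta_0$. The posterior depends on $\cY$ only through $y$. By part (2) and the Pythagorean theorem, every program with $\cY$-measurable inputs and values in $[-1,1]$ satisfies
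\begin{equation}\label{eq:exact}
N^{-1}\E|\hat\bm-\bm|^2\to\|\hat m-m\|^2 .
\end{equation}

\section{Proof of Theorem \ref{thm:sample}}

We run stochastic localization on the posterior. The point is to show that the final spin can be computed by programs from the noise that drives the process.

Let $z$ encode the noise of the channel and an independent Brownian motion $w$, and put $Y_t=t\sigma+w_t$. Let $\cY_t$ be generated by $y$ and $(Y_s)_{s\le t}$, so that $\E[\sigma\mid\cY_t]=y\oplus\tanh Y_t$. From now on, $\cG_t$ and $m_t$ denote the $\sigma$-field and the estimator associated with $\cY_t$, and $q_t=\|m_t\|^2$.

By Lemmas \ref{lem:contract} and \ref{lem:m}, the martingale $m_t$ is continuous in $\cH$. It tends to $\sigma$ as $t\to\infty$. With $L_t=W(m_t)+Y_t$, these lemmas and Lemma \ref{lem:onsager} also give
\begin{equation}\label{eq:TAP}
m_t=\tanh L_t\oplus y,\qquad L_t=Y_t+\beta Tm_t-\beta^2(1-q_t)m_t,\qquad\beta^2\E(1-m_t^2)^2<1 .
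\end{equation}
Define $\bar B_t=Y_t-\int_0^tm_s\,ds$. Let $\cA_t$ be the closure of the outputs of programs with inputs $y$ and $\bar B_s$, $s\le t$. This is a closed subspace that contains the constants and is preserved by Lipschitz functions. So $\cA_t=L^2(\cB_t)$ for some $\sigma$-field $\cB_t$, and $\cB_t\subset\cG_t$ by Lemma \ref{lem:closure}.

\begin{lem}\label{lem:endo}
The variable $\sigma$ lies in the closure of $\bigcup_t\cA_t$.
\end{lem}

\begin{proof}
Call $t$ \emph{good} if $m_s\in\cA_t$ for all $s\le t$. In that case $Y_s\in\cA_t$ for $s\le t$, and so $\cB_t=\cG_t$. The time $0$ is good. If the good times are unbounded, we are done. Otherwise their supremum $r$ is good, by continuity. We show that every $t_1>r$ close enough to $r$ is good, which is a contradiction.

Let $\cB=\cB_{t_1}$. For $t\in[r,t_1]$, put $v_t=m_t-\E[m_t\mid\cB]$. Suppose that $\delta=\|v_t\|>0$, and let $v=v_t/\delta$. We pair the middle equation in \eqref{eq:TAP} with $v$. Since $T$ preserves $\cA_{t_1}$, this gives
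\begin{equation}\label{eq:gron}
\delta\,Q\le\int_r^t\|v_s\|\,ds,\qquad Q=\delta^{-1}\ip v{L_t}-\beta\ip v{Tv}+\beta^2(1-q_t).
\end{equation}
It suffices to bound $Q$ below by a positive constant. Gronwall's inequality then gives $v_t=0$ on $[r,t_1]$. Below, $o(1)$ refers to $t_1\downarrow r$ and is uniform in $t$.

We have $v\in L^2(\cG_{t_1})$ and $v\perp L^2(\cG_r)$. Hence $g=\Gamma v=\Xi v$ is a standard Gaussian. By \eqref{eq:Wm}, it is independent of $m_r$. Also $\ip v\tau=\ip v{m_{t_1}-m_r}=o(1)$. Therefore $\ip v{Tv}=2\ip vg+o(1)$.

Let $(L,m,g)$ and $(L',m',g')$ be conditionally independent copies of $(L_t,m_t,g)$ given $\cB$. Put $k=(L-L')/\delta$, and write $m-m'=\delta Dk$. Here $D\in[0,1]$ is the mean slope of $x\mapsto\tanh x\oplus y$ between $L$ and $L'$. Then
\[
\E[D^2k^2]=2,\qquad\delta^{-1}\ip v{L_t}=\tfrac12\E[Dk^2],\qquad2\ip vg=\E[Dk(g-g')].
\]
Since $L_r$ is $\cB$-measurable and $\|L_t-L_r\|=o(1)$, we have $\|D-D_\circ\|=o(1)$, where $D_\circ=1-m_r^2$. Fix $a\in(0,\frac12)$. Completing the square in $k$, we get
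\begin{align*}
Q&=a+\E\big[\tfrac12D(1-aD)k^2-\beta Dk(g-g')\big]+\beta^2\E D_\circ+o(1)\\
&\ge a-\frac{\beta^2}2\E\Big[\frac{D\,(g-g')^2}{1-aD}\Big]+\beta^2\E D_\circ+o(1)\\
&\ge a-\beta^2\E\Big[\frac{D_\circ\,g^2}{1-aD_\circ}\Big]+\beta^2\E D_\circ+o(1)\ \ge\ a\Big(1-\frac{\beta^2\E D_\circ^2}{1-a}\Big)+o(1).
\end{align*}
The last line uses $\frac12\E[(g-g')^2\mid\cB]\le\E[g^2\mid\cB]$, and then the independence of $g$ and $D_\circ$. By \eqref{eq:TAP}, the final bound is positive when $a$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
By Lemma \ref{lem:endo}, there is a program $\Psi$ with inputs $y,\bar B_{s_1},\dots,\bar B_{s_k}$ and values in $[-1,1]$ such that $\|\Psi-\sigma\|^2\le\varepsilon/4$.

In $\R^N$, let $\bm_t=\E[\bs\mid J,\by,(\mathbf Y_s)_{s\le t}]$ and $\bar{\mathbf B}_t=\mathbf Y_t-\int_0^t\bm_s\,ds$. By L\'evy's characterization, $\bar{\mathbf B}$ is a standard Brownian motion in the filtration of $(J,\by,\mathbf Y)$. In particular, it is independent of $(J,\by)$.

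Both $\bm_s$ and $m_s$ are bounded martingales. So replacing the integral over $[0,t]$ by a Riemann sum of mesh $b$ causes a normalized mean square error of at most $tb$, both in $\R^N$ and in $\cH$. By Lemma \ref{lem:closure} and \eqref{eq:exact}, each term of the sum can be approximated by one program in both spaces. Thus the same programs approximate $\bar{\mathbf B}_{s_j}$ and $\bar B_{s_j}$ to any desired accuracy. Proposition \ref{prop:limit} and \eqref{eq:stable} now give
\[
\lim_N\frac1N\E\big|\Psi(J,\by,\bar{\mathbf B})-\bs\big|^2=\|\Psi-\sigma\|^2\le\varepsilon/4 .
\]
Taking signs increases the distance to $\bs$ by a factor of at most $2$.

The sampler runs $\Psi$ on a fresh Brownian motion at the times $s_1,\dots,s_k$. Given $(J,\by)$, the pair $(\sgn\Psi(J,\by,\bar{\mathbf B}),\bs)$ is a coupling of $\hat G_N^{\by}$ and $G_N^{\by}$. This proves the theorem.
\end{proof}

\appendix
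\section{Appendix}

\subsection{State evolution}
The following form of state evolution is proved by Bolthausen's conditioning argument \cite{Bol}.

\begin{lem}\label{lem:SE}
Let $w$ be a square-integrable random vector on $\Omega$. Let $\Gamma$ be any isometry from $\cH$ into a space of centered, jointly Gaussian variables that is independent of $w$. Let $J^0$ be a GOE matrix, and let $\mathbf w$ have i.i.d.\ rows distributed as $w$, independent of $J^0$. Run a program on $(J^0,\mathbf w)$ and on $(\Gamma+\Gamma^*,w)$. Then the joint empirical law of the vectors in the first run converges, in $\mathsf W_2$ and in probability, to the joint law of the variables in the second.
\end{lem}

\begin{proof}
Lipschitz functions preserve this convergence, so we argue by induction on the multiplications. Suppose that $\mathbf f_1,\dots,\mathbf f_k$ have been multiplied so far. Our induction hypothesis also states that their limits $f_j$ are orthonormal, that each $\Gamma^*f_j$ lies in the span of the $f_i$, and that all variables computed so far are functions of $w,\Gamma f_1,\dots,\Gamma f_k$.

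Let $\mathbf f$ be the next vector to be multiplied, with limit $f$. If $f$ lies in the span of the $f_j$, we replace $J^0\mathbf f$ by the corresponding combination of the $J^0\mathbf f_j$. This changes it by $o(\sqrt N)$, which is harmless by \eqref{eq:stable}. Otherwise, by linearity, we may assume that $f$ is a unit vector orthogonal to the $f_j$.

Given the past, the compression of $J^0$ to the orthogonal complement of the $\mathbf f_j$ is distributed as that of a fresh GOE matrix. Hence
\[
J^0\mathbf f=\mathbf g+\sum_jN^{-1}(\mathbf f\cdot J^0\mathbf f_j)\,\mathbf f_j+o(\sqrt N),
\]
where $\mathbf g$ is an independent standard Gaussian vector.

In $\cH$, the variable $\Gamma f$ is a standard Gaussian independent of the past. If $v$ is orthogonal to all the $f_j$, then $\Gamma v$ is independent of $f$, and so $\ip{\Gamma^*f}v=0$. Thus
\[
\Gamma^*f=\sum_j\ip f{\Gamma f_j}f_j=\sum_j\ip f{(\Gamma+\Gamma^*)f_j}f_j .
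\]
The two expressions for the product match. The conditional law of large numbers completes the induction.
\end{proof}

\subsection{The energy and entropy identities}\label{app:id}
We verify \eqref{eq:ids}. Put $A_0=\int_0^{q_*}s\zeta(s)\,ds=A-(1-q_*^2)/2$. By \eqref{eq:marg},
\[
\int_0^{q_*}\E D_s\,ds=q_*(1-q_*)+A_0 .
\]
Since $\Gamma\sigma=B_{q_*}+\Xi\tau$ and $\E[\sigma B_{q_*}]=\beta\int_0^{q_*}\E D_s\,ds$, we get
\[
\ip\sigma{T\sigma}=2\beta\big(q_*(1-q_*)+A_0\big)+\beta(1-q_*)^2=2\beta A .
\]
Next, It\^o's formula and \eqref{eq:marg} give
\[
\E u(q_*,X_{q_*})=u(0,0)+\frac{\beta^2}2A_0,\qquad\E[X_{q_*}M_{q_*}]=\beta^2\big(q_*(1-q_*)+2A_0\big).
\]
Insert these in \eqref{eq:s0}, using $h(\tanh x)=\log(2\cosh x)-x\tanh x$. The result is
\[
\fs(0)=\log2+u(0,0)-\tfrac32\beta^2A_0-\tfrac34\beta^2(1-q_*^2)=\mathcal P-\beta^2A .
\]

\end{document}
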